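# On the 2D Line-Tied Free Boundary Problem for Ideal Incompressible MHD

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a planar ideal incompressible plasma whose magnetic field is anchored in two conducting walls and whose free boundary meets these walls at contact points. We determine the critical contact angle for classical solvability. If all contact angles are smaller than $\pi/(4+2\alpha)$, every compatible $C^{1+\alpha}$ datum has a unique local solution of the same regularity. Neither smallness, surface tension nor the Rayleigh–Taylor sign condition is assumed. The bound is sharp: between parallel walls, if one angle is at least $\pi/(4+2\alpha)$, there are arbitrarily small compatible perturbations of a plasma at rest which have no $C^{1+\alpha}$ solution on any time interval. Thus the threshold is $\pi/4$, and the uniformly magnetized slab meeting its end plates orthogonally is ill-posed in every class $C^{1+\alpha}$.

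**MSC (2020):** 35Q35, 35R35, 76W05. **Keywords:** ideal MHD, free boundary, line-tying, contact angle, well-posedness, non-existence.

## 1. Introduction

This paper concerns the system

$$
\begin{cases}
\partial_tv+(v\cdot\nabla)v+\nabla p=(B\cdot\nabla)B,\\
\partial_tB+(v\cdot\nabla)B=(B\cdot\nabla)v,\\
\operatorname{div}v=\operatorname{div}B=0
\end{cases}
\quad\text{in }\Omega_t\subset\mathbb R^2,
\tag{1.1a}
$$

with the boundary conditions

$$
\mathfrak s=v\cdot n,\quad p=0,\quad B\cdot n=0\quad\text{on }\Gamma_t,
\qquad\qquad v=0\quad\text{on }W.
\tag{1.1b}
$$

The unknowns are the velocity $v$, the magnetic field $B$, the total pressure $p$ and the plasma region $\Omega_t$, whose outer normal is $n$. The region is a curvilinear quadrilateral. Two opposite sides $W^\pm$ are fixed segments of conducting walls, and $W=W^+\cup W^-$. The other two sides form the free boundary $\Gamma_t$, which moves with normal speed $\mathfrak s$. The exterior carries no magnetic field. The four vertices are the *contact points*, and the interior angles there are the *contact angles*.

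The field enters the plasma through $W^+$ and leaves through $W^-$. On an impermeable perfect conductor the electric field vanishes, which gives $(B\cdot n)v=0$. This explains the last condition in (1.1b), known as *line-tying*. It is the usual model for a flux tube rooted in the photosphere or in the end plates of a device; see [7, Ch. 4].

### 1.1. Background and Related Works

The results closest to ours fall into three groups.

* **Free boundaries without contact points.** Under the Rayleigh–Taylor sign condition $-\partial_np>0$, Hao and Luo [11] proved a priori estimates, and Gu and Wang [9] constructed solutions. Low-regularity Hadamard theories are due to Ifrim, Pineau, Tataru and Taylor [13] and to Hao and Yang [12]. Sun, Wang and Zhang [20] treated non-collinear plasma and vacuum fields. In two dimensions, Liu and Luo [15] showed that a non-vanishing tangential field can replace the sign condition, and Cai [2] proved global stability of a flat interface. In all these works the free boundary stays away from the walls.

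* **Walls without free boundaries.** For compressible ideal MHD, conducting walls were studied by Yanagisawa and Matsumura [21]. Fixed domains with corners were considered by Secchi [18] and by Guo and Wang [10]. When the field crosses the wall, each Elsässer variable $v\pm B$ solves a problem resembling the Euler equations with inflow and outflow, for which we refer to [1, 5].

* **Contact points without magnetic fields.** De Poyferré [3] obtained a priori estimates for gravity waves with small contact angles. Ming and Wang [16] proved well-posedness for capillary-gravity waves with acute angles.

To our knowledge, no existence or non-existence theorem was available for an ideal MHD free boundary that meets a wall. We settle the question of classical solvability for the planar problem (1.1).

### 1.2. Conservation of Energy

For a classical solution,

$$
\frac{d}{dt}\,\frac12\int_{\Omega_t}|v|^2+|B|^2\,dx=\int_{\partial\Omega_t}-p\,(v\cdot n)+(B\cdot n)(v\cdot B)\,d\ell=0 .
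$$

Alfvén waves are therefore reflected by the walls without loss. Whatever singularity is created at a contact point travels back along the free boundary.

### 1.3. Analysis of Corners and Equilibria

The following heuristic predicts the critical angle. Near $W^+$, the variable $v+B$ is transported toward the wall. Its normal component is fixed on the wall, and its tangential component on $\Gamma_t$ does not feel the pressure. The harmonic potential which adjusts it to these constraints thus has Neumann data on $W$ and Dirichlet data on $\Gamma_t$. In a sector of opening $\theta$, the first mode of this mixed problem is

$$
|x|^\lambda\cos\lambda\vartheta,\qquad \lambda=\frac{\pi}{2\theta}.
$$

Its gradient is smoother than $C^{1+\alpha}$ when $\lambda>2+\alpha$, that is, when

$$
\theta<\theta_\alpha:=\frac{\pi}{4+2\alpha}.
$$

The sign condition is not a reasonable hypothesis in this regime. For a static equilibrium, $-\partial_np=|B|^2\varkappa$, where $\varkappa$ is the curvature of the free boundary. By the Gauss–Bonnet formula, $\int\varkappa=\sum_i\theta_i-2\pi$, which is negative for acute angles. Appendix A gives, for every $\theta\in(0,\pi/2]$, a smooth equilibrium between parallel walls whose four angles equal $\theta$.

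### 1.4. Main Results

Fix $0<\alpha<1$. For non-integer $\mu>0$, $C^\mu$ denotes the Hölder space up to the boundary.

A datum $(\Omega,v_0,b)$, with $b$ the initial magnetic field, is **admissible** if the following conditions hold.

1. $\partial\Omega$ is a Jordan curve formed, in cyclic order, by a closed segment $W^+$, a closed $C^{2+\alpha}$ arc, a closed segment $W^-$ and another closed $C^{2+\alpha}$ arc. The four angles lie in $(0,\pi)$. We write $\Gamma$ for the union of the two arcs.
2. $v_0,b\in C^{1+\alpha}(\overline\Omega)$ are divergence free, and $v_0=0$ on $W$.
3. $b\cdot n=0$ and $b\neq0$ on $\Gamma$, while $\pm\,b\cdot n<0$ on $W^\pm$.

An admissible datum is **compatible** if there is $p_0\in C^{1+\alpha}(\overline\Omega)$ with

$$
\Delta p_0=\operatorname{tr}(\nabla b)^2-\operatorname{tr}(\nabla v_0)^2\ \text{ in }\Omega,\qquad p_0=0\ \text{ on }\Gamma,\qquad \nabla p_0=(b\cdot\nabla)b\ \text{ on }W.
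\tag{1.2}
$$

The last condition says that the initial acceleration vanishes on the walls. The function $p_0$ is unique.

Let $\eta$ be the flow map, $X=b\cdot\nabla$ and $Q_T=[0,T]\times\overline\Omega$. Since $B\circ\eta=X\eta$, problem (1.1) takes the standard Lagrangian form (cf. [9])

$$
\begin{cases}
\partial_t^2\eta-X^2\eta+(\nabla\eta)^{-\mathsf T}\nabla q=0,\quad\det\nabla\eta=1&\text{in }Q_T,\\
q=0\ \text{ on }\Gamma,\qquad\eta=\mathrm{id}\ \text{ on }W,\\
\eta(0)=\mathrm{id},\qquad\partial_t\eta(0)=v_0 .
\end{cases}
\tag{1.3}
$$

A **$C^{1+\alpha}$ solution** is a solution of (1.3) with $\partial_t\eta,X\eta\in C^{1+\alpha}(Q_T)$ and $q(t)\in C^1(\overline\Omega)$. As long as $\eta(t)$ is injective, this is the same as a solution of (1.1) whose $v$ and $B$ are $C^{1+\alpha}$ in space and time up to the boundary.

#### 1.4.1. Well-posedness below the critical angle

**Theorem 1.1.** *Let $(\Omega,v_0,b)$ be admissible, with all contact angles smaller than $\theta_\alpha$. A $C^{1+\alpha}$ solution exists on some interval $[0,T]$ if and only if the datum is compatible. In that case, for some $T>0$:*

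*(i) The solution is unique on $[0,T]$. Each $\eta(t)$ is a diffeomorphism onto its image, and the state at time $t$ is again a compatible datum with angles smaller than $\theta_\alpha$. In particular, $\Gamma_t\in C^{2+\alpha}$.*

*(ii) Let $(\Psi_j(\Omega),v_0^j,b^j)$ be compatible data, where $\Psi_j\to\mathrm{id}$ in $C^{2+\alpha}$ maps walls to walls, and $(v_0^j,b^j)\circ\Psi_j\to(v_0,b)$ in $C^{1+\alpha}$. For large $j$ their solutions exist on $[0,T]$. After composition with $\Psi_j$, the flow maps, velocities and magnetic fields converge in $C^{1+\alpha'}(Q_T)$ for every $\alpha'<\alpha$.*

*Remark.* The field may vanish or have closed lines inside $\Omega$. The two walls may lie on the same line, as for a coronal loop.

#### 1.4.2. Non-existence at and above the critical angle

**Theorem 1.2.** *Let $(\Omega,0,b)$ be compatible, with $W^\pm$ on parallel, possibly identical, lines. Suppose that some contact angle is at least $\theta_\alpha$. Then there are $v_0$, arbitrarily small in $C^{1+\alpha}$, such that $(\Omega,v_0,b)$ is compatible and has no $C^{1+\alpha}$ solution on any interval $[0,T]$.*

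The proof shows that such $v_0$ are residual in a Banach space of shear flows. Applying both theorems to the equilibria of Appendix A gives the following dichotomy.

**Corollary 1.3.** *Consider the equilibrium with contact angles $\theta\in(0,\pi/2]$. If $\theta<\pi/4$, problem (1.1) is locally well-posed near it in $C^{1+\alpha}$, in the sense of Theorem 1.1, for all sufficiently small $\alpha>0$. If $\theta\ge\pi/4$, local existence fails near it in $C^{1+\alpha}$ for every $\alpha\in(0,1)$.*

*Remark.* We make no claim about weaker solutions above the critical angle, about non-zero vacuum fields, or about three dimensions.

### 1.5. Main Strategies

Following Liu and Luo [15], we control the curvature of the free boundary through the non-vanishing tangential field. As in [15] and in the work of Shatah and Zeng [19], we recover vector fields from their curls and boundary data. Near a wall, however, the pressure is no smoother than $B$, so the usual evolution equation for the curvature loses derivatives. We transport instead the *stretching rates* of $v\pm B$ along $\Gamma_t$, whose equations contain only the first derivatives of the pressure. This leads to the mixed elliptic problem of §1.3.

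The iteration has two steps. We first predict the waves that travel toward the walls, and use them to define an acceleration. We then solve a one-dimensional wave equation on each field line. The acceleration is only $C^\alpha$, but its roughness is concentrated at the walls, and integration along transversal characteristics recovers a full derivative.

Section 2 derives the transport identities. Sections 3 and 4 contain the elliptic and propagation estimates. The iteration is constructed in §5 and estimated in §6, where Theorem 1.1 is proved. Section 7 proves Theorem 1.2.

## 2. Geometric Identities

We write $a^\perp=(-a_2,a_1)$, $\tau=n^\perp$, $u_n=u\cdot n$ and $u_\tau=u\cdot\tau$. The $C^\mu$ norm is denoted by $\|\cdot\|_\mu$ on $\overline\Omega$ and by $|\cdot|_\mu$ on $\Gamma$ or $W$. The indices $0$ and $1$ refer to $C^0$ and $C^1$.

Let $\eta$ be any map with $\partial_t\eta,X\eta\in C^{1+\alpha}(Q_T)$, $\eta(0)=\mathrm{id}$ and $\eta=\mathrm{id}$ on $W$. From now on $v$ and $B$ denote Lagrangian quantities. Set

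$$
D^\pm=\partial_t\pm X,\quad v=\partial_t\eta,\quad B=X\eta,\quad z^\pm=D^\pm\eta,\quad A=D^+D^-\eta,\quad F=\nabla\eta,\quad J=\det F .
$$

For $u\in C^0$ and $w\in C^1$ define the distributions

$$
\langle u,w\rangle=\operatorname{div}\big(\operatorname{adj}(\nabla w)\,u\big),\qquad[u,w]=\operatorname{curl}\big((\nabla w)^{\mathsf T}u\big),
$$

where $\operatorname{adj}$ is the adjugate matrix. With $\{f,g\}=\partial_1f\partial_2g-\partial_2f\partial_1g$, we have for $u\in C^1$

$$
\langle u,w\rangle=\{u_1,w_2\}+\{w_1,u_2\},\qquad[u,w]=\{u_1,w_1\}+\{u_2,w_2\}.
$$

Thus $\langle u,\eta\rangle$ and $[u,\eta]$ are $J$ times the Eulerian divergence and curl of $u$.

Since $\operatorname{div}b=0$, the operators $D^\pm$ obey the Leibniz rule for $\{\cdot,\cdot\}$. Consequently,

$$
\langle z^\pm,\eta\rangle=D^\pm J,\qquad
D^\mp\langle z^\pm,\eta\rangle=\langle A,\eta\rangle+\langle z^+,z^-\rangle,\qquad
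D^\mp[z^\pm,\eta]=[A,\eta]+[z^\pm,z^\mp].
\tag{2.1}
$$

On $\Gamma$ the field $X$ is tangential and does not vanish. Using $D^\mp B=Xz^\mp$, we find for the stretching rates

$$
D^\mp(B\cdot Xz^\pm)=Xz^+\!\cdot Xz^--XB\cdot A+X(B\cdot A)\quad\text{on }\Gamma .
\tag{2.2}
$$

These identities hold in distributions, by smooth approximation.

On $W$ we have $F\tau=\tau$, and therefore

$$
\operatorname{adj}(F)^{\mathsf T}n=n,\qquad B_n=Jb_n\quad\text{on }W.
\tag{2.3}
$$

If $J\ne0$, $u\in C^1$ and $\langle u,\eta\rangle=0$ on $W$, then

$$
Xu\cdot n=B_\tau\,\partial_\tau u_n-B_n\,\partial_\tau u_\tau\quad\text{on }W.
\tag{2.4}
$$

Indeed, the matrix $Y=\nabla u\,F^{-1}$ is trace free, $Y\tau=\partial_\tau u$, and $Xu=YB$.

Finally, let $\ell(u)=\int_{W^+}u_\tau$. Since $\Omega$ is simply connected, every continuous $u$ satisfies

$$
[u,\eta]=0,\ \ B\cdot u|_\Gamma=0,\ \ \ell(u)=0
\iff F^{\mathsf T}u=\nabla P\ \text{ for some }P\text{ with }P|_\Gamma=0.
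\tag{2.5}
$$

For a solution, $F^{\mathsf T}A=-\nabla q$, and (2.1) gives $\langle A,\eta\rangle=-\langle z^+,z^-\rangle$. At $t=0$ we have $\langle z^+,z^-\rangle=\operatorname{tr}(\nabla b)^2-\operatorname{tr}(\nabla v_0)^2$, and $A=-Xb$ on $W$. Hence $q(0)$ satisfies (1.2), so compatibility is necessary.

## 3. Elliptic Preparations

In §§3–6 all angles are smaller than $\theta_\alpha$. Constants $C$ depend only on $\Omega$, $\alpha$, an upper bound for $\|v_0\|_{1+\alpha}+\|b\|_{1+\alpha}$, and lower bounds for $|b|$ on $\Gamma$ and $|b_n|$ on $W$. Constants $C_R$ may also depend on a parameter $R\ge1+\|b\|_{1+\alpha}$. We put

$$
\gamma=\tfrac{1+\alpha}2,\qquad\delta=\min(\alpha,1-\alpha).
$$

We use two classical facts for non-integer $\mu\le2+\alpha$; see [6]. A harmonic function with $C^\mu$ Dirichlet data on a $C^{2+\alpha}$ arc is $C^\mu$ up to the arc, with the local Schauder estimate. The Cauchy integral of a compactly supported $C^\mu$ density on a line is $C^\mu$ up to the line from each side.

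### 3.1. The Mixed Problem

The next lemma belongs to the corner theory of [8, 14]. We include a direct proof.

**Lemma 3.1.** *Let $0<\mu\le2+\alpha$ be non-integer, $g\in C^\mu(\Gamma)$ and $h\in C^\mu(W)$. There is a holomorphic $\Psi\in C^\mu(\overline\Omega)$ such that $\operatorname{Re}\Psi=g$ on $\Gamma$ and $\operatorname{Im}\Psi-h$ is constant on each of $W^\pm$. It is unique up to an imaginary constant, and can be chosen with $\|\Psi\|_\mu\le C(|g|_\mu+|h|_\mu)$.*

*Proof.* Uniqueness follows from reflection across $W$ and the maximum principle.

Prolong $W^\pm$ slightly; the added pieces lie outside $\overline\Omega$. Extend $h$ with compact support in the prolonged segments. Cauchy integrals give holomorphic functions $\Psi^\pm\in C^\mu(\overline\Omega)$ with $\operatorname{Im}\Psi^\pm=h$ on $W^\pm$. Let $P^0=\sum\zeta^\pm\operatorname{Re}\Psi^\pm$, where the cutoffs $\zeta^\pm$ have disjoint supports and equal $1$ near the prolonged segments. Then $\Delta P^0$ is smooth and vanishes near $W$. It suffices to estimate the solution of

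$$
\Delta P=-\Delta P^0,\qquad P=g-P^0\ \text{ on }\Gamma,\qquad\partial_nP=0\ \text{ on }W,
$$

and to take $\operatorname{Re}\Psi=P^0+P$. A bounded solution, continuous on $\overline\Omega$, is given by the Lax–Milgram lemma and the maximum principle, after approximating $g$ if $\mu<1$. Near $W$ it extends evenly as a harmonic function. The Schauder estimate therefore gives the bound away from the corners.

Place a corner at $0$, with the wall along the positive $x_1$-axis. The even harmonic polynomials $\operatorname{Re}(x_1+ix_2)^j$, $j\le2$, restrict to $\Gamma$ as $s^j\cos j\theta+O(s^{j+1})$, where $s$ is arclength. Here $\cos j\theta\neq0$. After subtracting a combination of those with $j<\mu$, we may assume that $P=O(|x|^\mu)$ on $\Gamma$.

Choose $\nu$ with $\mu<\nu<\pi/(2\theta)$. On the doubled corner, near $0$, the function $|x|^\mu\cos\nu\vartheta$ is superharmonic and comparable to $|x|^\mu$. Hence $P=O(|x|^\mu)$ there. Rescaled Schauder estimates on dyadic annuli now give $P\in C^\mu$ up to the corner, with the stated bound.

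The bound passes to the conjugate function by the Cauchy–Riemann equations. For $\mu<1$ one uses $|\nabla\Psi|\lesssim\operatorname{dist}(\cdot,\partial\Omega)^{\mu-1}$. ∎

### 3.2. Div-Curl Systems

Let $C^{\alpha-1}=\{\operatorname{div}G:G\in C^\alpha(\overline\Omega)\}$, with the quotient norm. This space contains $L^\infty$. Put

$$
\mathcal Y^\mu=(C^{\mu-1})^2\times C^\mu(\Gamma)\times C^\mu(W),
$$

and define

$$
\mathcal Eu=(\operatorname{div}u,\ \operatorname{curl}u,\ b\cdot u|_\Gamma,\ u_n|_W,\ \ell(u)),\qquad
\mathcal Fy=(\operatorname{div}y,\ \operatorname{curl}y,\ y_1|_\Gamma,\ y_2|_W).
$$

For $\mathcal F$, the unknown $y_2$ is taken modulo constants, and the last entry modulo constants on each wall. Functions may be complex valued; dot products are always bilinear.

**Lemma 3.2.** *The map $\mathcal E:C^\mu\to\mathcal Y^\mu\times\mathbb C$ is an isomorphism for $\mu=\alpha,1+\alpha$. The map $\mathcal F:C^\mu\to\mathcal Y^\mu$ is an isomorphism for $\mu=\alpha,1+\alpha,1+\gamma$.*

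*Proof.* It suffices to treat real data. Extension to $\mathbb R^2$ and Newtonian potentials reduce the problem to zero divergence and curl. For $\mathcal F$, take $y=(\operatorname{Re}\Psi,-\operatorname{Im}\Psi)$ in Lemma 3.1. For $\mathcal E$, take $u=\nabla\operatorname{Re}\Psi$ and apply Lemma 3.1 with exponent $\mu+1$ to primitives of the prescribed $u_\tau$ on $\Gamma$ and $u_n$ on $W$. The value of $\ell(u)$ fixes the difference between the integration constants on the two arcs. Injectivity follows from the uniqueness in Lemma 3.1. ∎

Call a time-independent, possibly complex, map $\eta$ **$R$-close** if $\eta=\mathrm{id}$ on $W$ and

$$
\|\eta-\mathrm{id}\|_{1+\alpha}+\|B-b\|_1\le\varepsilon_0,\qquad\|B\|_{1+\alpha}\le R,\qquad B=X\eta .
$$

The small constant $\varepsilon_0$ is independent of $R$. Set

$$
\mathcal E_\eta u=\big(\langle u,\eta\rangle,\ [u,\eta],\ B\cdot u|_\Gamma,\ u_n|_W,\ \ell(u)\big).
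$$

**Lemma 3.3.** *Let $\eta$ be $R$-close.*

*(a) $\mathcal E_\eta:C^\mu\to\mathcal Y^\mu\times\mathbb C$ is an isomorphism for $\mu=\alpha,1+\alpha$. For $\mu=\alpha$ its inverse has norm at most $C$.*

*(b) Every $u\in C^{1+\alpha}$ satisfies*

$$
\|u\|_{1+\alpha}\le C\big(\|\langle u,\eta\rangle\|_\alpha+\|[u,\eta]\|_\alpha+|B\cdot Xu|_{\alpha,\Gamma}+|u_n|_{1+\alpha,W}+\|u\|_\alpha\big).
$$

*(c) For $g\in C^{1+\alpha}(W)$,*

$$
\|\mathcal E_\eta^{-1}(0,0,0,\partial_\tau g,0)\|_0\le C|g|_\alpha^\alpha\,|g|_{1+\alpha}^{1-\alpha}.
$$

*Proof.* (a) The operator $K=\mathcal E^{-1}(\mathcal E-\mathcal E_\eta)$ satisfies

$$
\|Ku\|_\alpha\le C\varepsilon_0\|u\|_\alpha,\qquad\|Ku\|_{1+\alpha}\le C\varepsilon_0\|u\|_{1+\alpha}+CR\|u\|_\alpha .
$$

So $\sum K^j$ converges in both spaces.

(b) For $\eta=\mathrm{id}$ this follows from Lemma 3.2, because $|b\cdot u|_{1+\alpha}\le C(|b\cdot Xu|_\alpha+\|u\|_\alpha)$ on $\Gamma$. Passing to $\eta$ changes the right side by at most $C\varepsilon_0\|u\|_{1+\alpha}$.

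(c) Perturbing $\mathcal F$ in the same way, we find $y$ with

$$
\langle y,\eta\rangle=[y,\eta]=0,\qquad y_1|_\Gamma=0,\qquad\partial_\tau y_2|_W=-\partial_\tau g,
$$

and $\|y\|_\mu\le C|g|_\mu$ for $\mu=\alpha,1+\alpha$. Let $G=F^{-\mathsf T}\nabla y_1$. The two equations for $y$ give $\operatorname{adj}(F)G=(\nabla y_2)^\perp$. Hence $\langle G,\eta\rangle=0$, and $G_n=-\partial_\tau y_2$ on $W$ by (2.3). Together with (2.5), this shows that $\mathcal E_\eta G=(0,0,0,\partial_\tau g,0)$. Now use the interpolation inequality $\|\nabla y\|_0\le C\|y\|_\alpha^\alpha\|y\|_{1+\alpha}^{1-\alpha}$. ∎

## 4. Linear Propagation Estimates

### 4.1. The Acceleration Near the Walls

The weighted Schauder estimate at exponent $\alpha$ alone would lose a logarithm upon integration along field lines. Freezing the coefficients gives the following refinement.

**Lemma 4.1.** *Let $\eta$ be $R$-close, and let $G\in C^\alpha(\overline\Omega)$ satisfy*

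$$
\langle G,\eta\rangle=f\in C^\alpha,\qquad[G,\eta]=0,\qquad B\cdot G|_\Gamma=0 .
$$

*Then $G$ is locally $C^{1+\alpha}$ on $\overline\Omega\setminus W$. For $\rho=\operatorname{dist}(x,W)$ and $d=|x-x'|\le\rho/4$,*

$$
|\nabla G(x)|\le M\rho^{\alpha-1}+N,\qquad
|\nabla G(x)-\nabla G(x')|\le M\rho^{\alpha-1-\gamma}d^\gamma+N\rho^{\delta-1}d^\alpha,
\tag{4.1}
$$

*where $M=C\|G\|_\alpha$ and $N=C_R(\|G\|_\alpha+\|f\|_\alpha)$.*

*Proof.* We enlarge $M$ and $N\ge M$ as needed. Let $\zeta$ be a standard cutoff supported in the disc of radius $\rho/2$ about $x$, equal to $1$ on the disc of radius $\rho/4$. Since $\mathcal E_\eta(\zeta G)\in\mathcal Y^{1+\alpha}\times\mathbb C$, Lemma 3.3(a) gives $\zeta G\in C^{1+\alpha}$.

Choose $x_0\in\Gamma\cap\operatorname{supp}\zeta$ if this set is non-empty, and $x_0=x$ otherwise. Put $U=\zeta\,(G-G(x_0))$. On $\Gamma$ we have $B\cdot XG=-XB\cdot G$. Lemma 3.3(b) therefore gives

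$$
\|U\|_{1+\alpha}\le M\rho^{-1}+N\rho^{-\alpha}.
$$

As $\nabla U$ vanishes at the nearest point of $W$, the first inequality in (4.1) follows. Applying these bounds at every point of $\operatorname{supp}\zeta$, we also see that on this set $|\nabla G|\le N\rho^{\alpha-1}$, and the $C^\alpha$ seminorm of $\nabla G$ is at most $N\rho^{-1}$.

Let $\eta_0$ be the linear map with matrix $F_0=F(x_0)$. If $x_0\in\Gamma$, put $B_0=B(x_0)$ and $b_0=b(x_0)$; otherwise put $B_0=b_0=e_1$. Consider

$$
\mathcal F_0U=\big(\langle U,\eta_0\rangle,\ [U,\eta_0],\ B_0\cdot U|_\Gamma,\ b_0^\perp\cdot U|_W\big).
$$

The substitution $y=(b_0\cdot U,\,b_0^\perp\cdot U)$ only mixes the divergence and the curl. It turns $\mathcal F_0$ into an $O(\varepsilon_0)$ constant-coefficient perturbation of $\mathcal F$. So $\mathcal F_0$ is uniformly invertible on both $C^{1+\alpha}$ and $C^{1+\gamma}$, modulo constants.

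We have

$$
\langle U,\eta_0\rangle=\operatorname{adj}(F_0)(G-G(x_0))\cdot\nabla\zeta+\big(\zeta f+\zeta\langle G,\eta_0-\eta\rangle\big).
$$

The first term has $C^\gamma$ norm at most $M\rho^{\alpha-1-\gamma}+N\rho^{-\gamma}$, by the gradient bound. Since $|F-F_0|\le C\rho^\alpha$ on $\operatorname{supp}\zeta$, the second has $C^\alpha$ norm at most $N(\rho^{-\alpha}+\rho^{\alpha-1})$. The term $[U,\eta_0]$ splits in the same way. On $\Gamma$,

$$
B_0\cdot U=\zeta\,(B_0-B)\cdot G,
$$

whose $C^{1+\alpha}$ norm is at most $N\rho^{-\alpha}$. On $W$, $U=0$.

Inverting $\mathcal F_0$ on each part, we obtain $U=U'+U''$ modulo a constant, with

$$
\|U'\|_{1+\gamma}\le M\rho^{\alpha-1-\gamma}+N\rho^{-\gamma},\qquad\|U''\|_{1+\alpha}\le N\rho^{\delta-1}.
$$

Since $(d/\rho)^\gamma\le(d/\rho)^\alpha$, this proves (4.1). ∎

### 4.2. The Wave Equation on Field Lines

Extend $b$ to a compactly supported $C^{1+\alpha}$ field on $\mathbb R^2$, and let $\phi_s$ be its flow. Trajectories enter and leave $\overline\Omega$ only through $W$. Define

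$$
I^\pm f(t,x)=\int_0^tf(t-s,\phi_{\pm s}x)\,ds,
$$

so that $D^\mp I^\pm f=f$. For small $t$, this is defined at all points of $\overline\Omega$ outside a neighborhood of $W^\mp$. In this sense $z^\pm$ is *outgoing* at $W^\pm$.

Let $\mathcal X_T$ be the complex affine space of maps $\eta$ with

$$
\eta(0)=\mathrm{id},\qquad\partial_t\eta(0)=v_0,\qquad\eta|_W=\mathrm{id},\qquad
\|\eta\|_{\mathcal X}:=\|\partial_t\eta\|_{C^{1+\alpha}(Q_T)}+\|X\eta\|_{C^{1+\alpha}(Q_T)}<\infty .
$$

**Proposition 4.2.** *Let $T$ be small. Suppose that $\|G\|_{C^\alpha(Q_T)}\le M$, that each $G(t)$ satisfies (4.1), and that $G(0)=-Xb$ on $W$. Then $D^+D^-\eta=G$ has a unique solution in $\mathcal X_T$, and*

$$
\|\eta\|_{\mathcal X}\le C(1+M+NT^\delta).
$$

*Proof.* Solve $D^\mp z^\pm=G$ along characteristics, with $z^\pm(0)=z_0^\pm:=v_0\pm b$ and $z^++z^-=0$ on $W$. Then $\eta=\mathrm{id}+\frac12\int_0^t(z^++z^-)$ satisfies $D^\pm\eta=z^\pm$, and it is the only possible solution. We must bound $z^\pm$ in $C^{1+\alpha}(Q_T)$.

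Near $W^+$ use the $C^{1+\alpha}$ coordinates $x=\phi_s(\xi)$, with $\xi\in W^+$ and $0\le s\le s_0$. There $X=\partial_s$ and $s\simeq\rho$. The bounds (4.1) persist for $d\le cs$, with $CM$ and $C(M+N)$ in place of $M$ and $N$. We have

$$
z^+=z_0^+(\xi,s+t)+\int_0^tG(t-t',\xi,s+t')\,dt',
$$

$$
z^-=\int_0^{\min(t,s)}G(t-t',\xi,s-t')\,dt'+
\begin{cases}z_0^-(\xi,s-t),&s\ge t,\\-z^+(t-s,\xi,0),&s\le t.\end{cases}
$$

Since $\nabla G$ is integrable in $s$, we may differentiate in $(\xi,s)$. Apart from terms coming from the data, from $z^+|_W$ and from $G|_W$, we obtain integrals of $\nabla G$ along characteristics. These are bounded by $C(M+NT)$.

Compare two such integrals at points of $Q_T$ a distance $d$ apart. At equal times the two characteristics are within $Cd$ of each other. The times at which only one of them is defined, or at which $s\le C'd$, have measure $O(d)$. By the first bound in (4.1) they contribute at most

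$$
C\big(Md^\alpha+(M+N)\min(d,T)\big).
$$

By the second bound, the remaining times contribute at most

$$
CMd^\gamma\int_d^\infty s^{\alpha-1-\gamma}\,ds+C(M+N)\,d^\alpha\int_0^Ts^{\delta-1}\,ds\le C(M+NT^\delta)\,d^\alpha .
$$

Together with $\partial_tz^\pm=G\pm\partial_sz^\pm$, this gives the estimate for $z^+$. It then gives the estimate for $z^-$ on each side of $\{s=t\}$.

The two formulas for $z^-$ agree on $\{s=t\}$ because $v_0=0$ on $W$. The jump of $\partial_sz^-$ is, up to sign,

$$
\big(\partial_sz_0^+-\partial_sz_0^-+2G(0)\big)\big|_{s=0}=2\,(Xb+G(0))|_W=0 .
$$

So $z^-$ is $C^{1+\alpha}$ across this surface.

The wall $W^-$ is symmetric. Away from the walls, $z^\pm=z_0^\pm\circ\phi_{\pm t}+I^\pm G$, and the same argument applies with $\rho$ bounded below. ∎

## 5. Construction of the Iteration

Let the datum be compatible, and put $\mathfrak B_R=\{\eta\in\mathcal X_T:\|\eta\|_{\mathcal X}\le R\}$. We always take $T$ small depending on $R$. For $\eta\in\mathfrak B_R$,

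$$
\|z^\pm(t)-z^\pm(t')\|_\alpha+\|F(t)-F(t')\|_\alpha\le CR|t-t'|,\qquad\|z^\pm(t)-z_0^\pm\|_1\le CRt^\alpha .
\tag{5.1}
$$

Hence every $\eta(t)$ is $R$-close, and $\|z^\pm\|_1\le C$.

### 5.1. Prediction of the Outgoing Waves

Fix smooth functions $\chi^\pm$ with $\chi^++\chi^-=1$ and $\chi^\pm=1$ near $W^\pm$. Set

$$
\sigma=\chi^+-\chi^-,\qquad z=\chi^+z^++\chi^-z^-=v+\sigma B .
$$

The field $z$ is outgoing at both walls. On $\operatorname{supp}\chi^\pm$, define the predicted curls

$$
\omega^\pm=(\operatorname{curl}z_0^\pm)\circ\phi_{\pm t}+I^\pm[z^\pm,z^\mp].
$$

On $\Gamma\cap\operatorname{supp}\chi^\pm$, define the predicted stretching rates and their defects by

$$
\Lambda^\pm=(b\cdot Xz_0^\pm)\circ\phi_{\pm t}+I^\pm(Xz^+\!\cdot Xz^--XB\cdot A),\qquad m^\pm=I^\pm(B\cdot A).
$$

Integrating (2.2) gives

$$
Xm^\pm=B\cdot Xz^\pm-\Lambda^\pm,\qquad\partial_tm^\pm=B\cdot A\pm Xm^\pm .
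\tag{5.2}
$$

In particular, $m^\pm(t)\in C^{1+\alpha}$. Moreover,

$$
\|\omega^\pm\|_\alpha+|\Lambda^\pm|_\alpha+|m^\pm|_\alpha\le C+C_RT\le C .
\tag{5.3}
$$

By Lemma 3.3(a), we may define $r(t),u(t)\in C^{1+\alpha}$ by

$$
\mathcal E_\eta r=\Big(\sum\chi^\pm\langle z^\pm,\eta\rangle,\ \sum\chi^\pm\big([z^\pm,\eta]-\omega^\pm\big),\ \sum\chi^\pm m^\pm,\ \sigma(B_n-b_n),\ 0\Big),\qquad u=z-r .
\tag{5.4}
$$

Then $u_n=\sigma b_n$ on $W$, and $\langle u,\eta\rangle=0$ near $W$.

### 5.2. Definition of the Iterates

Define the new acceleration $G$ by

$$
\mathcal E_\eta G=\big(-\langle z^+,z^-\rangle,\ 0,\ 0,\ -\sigma Xu\cdot n,\ 0\big).
\tag{5.5}
$$

The iterate $\Phi(\eta)$ is the solution of $D^+D^-\Phi(\eta)=G$ given by Proposition 4.2. Its hypotheses are verified in §6.1.

### 5.3. Fixed Points and Solutions

**Proposition 5.1.** *A real $\eta\in\mathfrak B_R$ solves (1.3) if and only if $A=G$.*

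*Proof.* Let $\eta$ be a solution. Then $J=1$, $[A,\eta]=0$ and $B\cdot A|_\Gamma=0$. By (2.1) and (2.3), the right side of (5.4) vanishes, so $u=z$. On $W$ we have $z_n=\sigma b_n$ and $A=(\partial_t-\sigma X)z$, whence $A_n=-\sigma Xz\cdot n$. Thus $A$ satisfies (5.5).

Conversely, let $A=G$. By (2.5), $F^{\mathsf T}A=-\nabla q$ with $q|_\Gamma=0$. It remains to show that $J=1$.

By (2.1) and (5.5), $D^\mp\langle z^\pm,\eta\rangle=0$. Hence $\langle z^\pm,\eta\rangle=0$ on $\operatorname{supp}\chi^\pm$. Likewise $[z^\pm,\eta]=\omega^\pm$ and $m^\pm=0$ there. So (5.4) and (2.5) give

$$
F^{\mathsf T}r=\nabla P,\qquad P|_\Gamma=0,\qquad\langle r,\eta\rangle=0 .
$$

On $W$ we have $r_\tau=\partial_\tau P$. By (5.5) and (2.4),

$$
\partial_tr_n=A_n+\sigma Xz\cdot n=\sigma Xr\cdot n=\sigma(B_\tau\partial_\tau r_n-B_n\partial_\tau r_\tau).
\tag{5.6}
$$

Put $a=JF^{-1}F^{-\mathsf T}$ and $E=\int_\Omega a\nabla P\cdot\nabla P$. For every $\varphi\in H^1$ vanishing on $\Gamma$,

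$$
\int_\Omega a\nabla P\cdot\nabla\varphi=\int_Wr_n\varphi .
$$

By Lemma 6.1 below, $r$ is Lipschitz in time and $r(0)=0$. Differentiating this identity gives, for almost every $t$,

$$
E'=2\int_WP\,\partial_tr_n-\int_\Omega\partial_ta\,\nabla P\cdot\nabla P .
$$

We insert (5.6) and integrate by parts, using $P=0$ at the contact points:

$$
E'\le2\int_W\sigma\,(B_nr_\tau^2-B_\tau r_\tau r_n)+C_R\int_W|P||r|+C_RE .
$$

In the Eulerian domain $\eta(t,\Omega)$, the field $r$ is divergence and curl free. For $V=\sigma B$, the Rellich identity reads

$$
\operatorname{div}\big(\tfrac12|r|^2V-(V\cdot r)r\big)=\tfrac12|r|^2\operatorname{div}V-\nabla V:(r\otimes r).
$$

On the free boundary $V\cdot n=V\cdot r=0$. Integration therefore yields

$$
\int_W\sigma\,(B_nr_\tau^2-B_\tau r_\tau r_n)\le\frac12\int_W\sigma B_n|r|^2+C_RE .
$$

Now $\sigma B_n\le-c<0$ on $W$, and $\int_WP^2\le CE$. Hence $E'\le C_RE$, so $r=0$.

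By (5.4) and (2.3), $J=1$ on $W$. Finally, $D^+D^-J=0$, with $J(0)=1$ and $\partial_tJ(0)=\operatorname{div}v_0=0$. Integration along characteristics gives $J\equiv1$. ∎

## 6. Estimates for the Iteration

### 6.1. Uniform Bounds

**Lemma 6.1.** *For $\eta\in\mathfrak B_R$ we have $r(0)=0$ and*

$$
\|u(t)-u(t')\|_\alpha+\|r(t)-r(t')\|_\alpha\le CR|t-t'|,\qquad\|u(t)\|_{1+\alpha}\le C .
$$

*Proof.* The right side of (5.4) vanishes at $t=0$. It is $CR$-Lipschitz in time with values in $\mathcal Y^\alpha\times\mathbb C$. Indeed, for the brackets and for $B_n$ this follows from (5.1) and the divergence form of the brackets. For $m^\pm$ it follows from (5.2). For $\omega^\pm$ it follows from (5.3) and

$$
\partial_t(\chi^\pm\omega^\pm)=\pm\operatorname{div}(\chi^\pm\omega^\pm b)\mp\omega^\pm X\chi^\pm+\chi^\pm[z^\pm,z^\mp].
$$

The operator $\mathcal E_{\eta(t)}$ on $C^\alpha$ is also $CR$-Lipschitz in $t$. By Lemma 3.3(a),

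$$
\|r(t)-r(t')\|_\alpha\le CR|t-t'|\,(1+\|r(t')\|_\alpha).
$$

Taking $t'=0$ gives $\|r\|_\alpha\le CRT\le1$. The Lipschitz bounds follow.

Next, (5.4) and (5.2) give

$$
\langle u,\eta\rangle=\sum\operatorname{adj}(F)z^\pm\cdot\nabla\chi^\pm,\qquad
[u,\eta]=\sum\big(\chi^\pm\omega^\pm+F^{\mathsf T}z^\pm\cdot(\nabla\chi^\pm)^\perp\big),
$$

$$
B\cdot Xu=\sum\big(\chi^\pm\Lambda^\pm+(B\cdot z^\pm-m^\pm)X\chi^\pm\big)+XB\cdot r\quad\text{on }\Gamma .
$$

All these are bounded by $C$ in $C^\alpha$, by (5.3) and $|XB\cdot r|_\alpha\le CR^2T$. Since $u_n=\sigma b_n$ on $W$, Lemma 3.3(b) completes the proof. ∎

**Lemma 6.2.** *For $\eta\in\mathfrak B_R$ we have $G(0)=-\nabla p_0$ and $\|G\|_{C^\alpha(Q_T)}\le CR^\alpha$.*

*Proof.* Since $\|\langle z^+,z^-\rangle\|_0\le C$, Lemmas 3.3(a) and 6.1 give $\|G(t)\|_\alpha\le C$.

At $t=0$ we have $u=v_0+\sigma b$, and $Xv_0\cdot n=0$ on $W$ by (2.4). So the wall datum in (5.5) is $-Xb\cdot n$. By (1.2), $G(0)=-\nabla p_0$.

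By (2.4), the wall datum at any time is

$$
h=\sigma B_n\partial_\tau u_\tau-B_\tau\partial_\tau b_n .
$$

Fix $t,t'$ and put $g=\sigma B_n(t)\,(u_\tau(t)-u_\tau(t'))$. Lemma 6.1 and (5.1) give

$$
|h(t)-h(t')-\partial_\tau g|_\alpha\le C_R|t-t'|,\qquad|g|_\alpha\le CR|t-t'|,\qquad|g|_{1+\alpha}\le C(1+R^2T)\le C .
$$

The bracket $\langle z^+,z^-\rangle$ is $C_R$-Lipschitz in time with values in $C^{\alpha-1}$, by its symmetry and divergence form. Therefore

$$
\mathcal E_{\eta(t)}\big(G(t)-G(t')\big)=(0,0,0,\partial_\tau g,0)+O(C_R|t-t'|)\quad\text{in }\mathcal Y^\alpha\times\mathbb C .
$$

Parts (a) and (c) of Lemma 3.3 give

$$
\|G(t)-G(t')\|_0\le C(R|t-t'|)^\alpha+C_R|t-t'|\le CR^\alpha|t-t'|^\alpha .\qquad∎
$$

By Lemmas 4.1 and 6.2, $G$ satisfies the hypotheses of Proposition 4.2 with $M=CR^\alpha$ and $N=C_R$. For $T$ small depending on $R$, we conclude that

$$
\|\Phi(\eta)\|_{\mathcal X}\le C_1R^\alpha\qquad\text{for all }\eta\in\mathfrak B_R,
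\tag{6.1}
$$

with $C_1$ independent of $R$.

### 6.2. Variational Estimates

We deduce contraction from holomorphy, in the spirit of Earle and Hamilton [4]. This is the reason for allowing complex maps.

Take $R$ so large that $C_1R^\alpha\le R/4$. Let $\eta\in\mathfrak B_{R/2}$, and let $\xi$ be a direction in $\mathcal X_T$ with $\|\xi\|_{\mathcal X}=1$. Then $\eta+c\xi\in\mathfrak B_R$ for complex $c$ with $|c|\le R/2$.

For fixed $t$, the operator $\mathcal E_{\eta+c\xi}$ is affine in $c$ and invertible, and the right side of (5.4) is polynomial in $c$. So $u(t)\in C^{1+\alpha}$ and $G(t)\in C^\alpha$ are holomorphic in $c$. By the formulas in Proposition 4.2, so are the point values of $D^\pm\Phi(\eta+c\xi)$. By (6.1) and Vitali's theorem, the same holds for the point values of their first derivatives.

The $\mathcal X$-norm is built from suprema of these point values and of their Hölder quotients. Cauchy's inequality therefore gives

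$$
\big\|\partial_c\Phi(\eta+c\xi)|_{c=0}\big\|_{\mathcal X}\le\frac{C_1R^\alpha}{R/2}\le\frac12 .
$$

Thus $\Phi$ is a contraction of the convex complete set $\mathfrak B_{R/2}$.

### 6.3. Proof of Theorem 1.1

Necessity of compatibility was shown in §2. Suppose that the datum is compatible.

Apply Lemma 4.1 with $\eta=\mathrm{id}$, and then Proposition 4.2, to $G=-\nabla p_0$. This produces a real element of $\mathfrak B_{R/2}$ when $R$ is large. The map $\Phi$ preserves real elements, so its fixed point is real. By Proposition 5.1 it solves (1.3).

By (5.1), $\eta(t)$ is $C^1$-close to the identity and $B$ is uniformly close to $b$. So $\eta(t)$ is a diffeomorphism, and the angles remain smaller than $\theta_\alpha$. The arcs of $\Gamma_t$ are integral curves of a non-vanishing $C^{1+\alpha}$ field, hence of class $C^{2+\alpha}$. The state at time $t$ is therefore admissible. It is compatible by the argument of §2.

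Any two solutions lie in $\mathfrak B_{R/2}$ if $R$ is large. For small $T$ both are fixed points of $\Phi$, so they agree near $t=0$. Restarting from the last time of agreement proves uniqueness on $[0,T]$.

All constants above are uniform along the sequence in (ii). Hence those solutions exist on a common interval, with bounded $\mathcal X$-norms. By the Arzelà–Ascoli theorem, every subsequence has a further subsequence converging in $C^{1+\alpha'}$ to a $C^{1+\alpha}$ solution. Uniqueness identifies the limit. ∎

## 7. Non-Existence for Large Contact Angles

We prove Theorem 1.2. The results of §§3–6 are not used, apart from the notation $\phi_s$, $I^\pm$, $\chi^\pm$ and $\|\cdot\|_{\mathcal X}$.

### 7.1. A Space of Compatible Perturbations

After an isometry, and the symmetry $b\mapsto-b$ if necessary, the contact point is $0$ and $W^+$ lies on the positive $x_1$-axis. The tangent cone of $\Omega$ at $0$ is

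$$
K=\{0<\vartheta<\theta\},\qquad\lambda=\frac{\pi}{2\theta}\le2+\alpha,
$$

and $b(0)$ points along the ray $\vartheta=\theta$.

Let $k=(-\sin\vartheta_0,\cos\vartheta_0)$ with $\vartheta_0>0$ small. Then $k\cdot b(0)>0$, and $k\cdot x\le0$ on $W^+$. Because the walls are parallel, a thin strip $\{0\le k\cdot x\le s_1\}$ is disjoint from $W^-$. Put

$$
\mathfrak F=\{f\in C^{1+\alpha}(\mathbb R):\operatorname{supp}f\subset[0,s_1]\},\qquad v_f=f(k\cdot x)\,k^\perp .
$$

Each $v_f$ is divergence free, vanishes on $W$, and has $\operatorname{tr}(\nabla v_f)^2=0$. Hence $(\Omega,v_f,b)$ is compatible, with the same $p_0$ for all $f$.

Let $\mathfrak F_j$ consist of those $f$ for which a solution exists on $[0,1/j]$ with $\|\eta\|_{\mathcal X}\le j$. This set is closed, by the Arzelà–Ascoli theorem. By Baire's theorem, it suffices to prove that it has empty interior.

Suppose otherwise. Fix $\psi\in C^{1+\alpha}(\mathbb R)$ with

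$$
\psi\ge0,\qquad\operatorname{supp}\psi\subset[0,1],\qquad\psi(s)=(1-s)^{1+\alpha}\ \text{ on }[\tfrac12,1].
$$

Then there are $f$ and $\kappa>0$ such that both $f+\kappa\varepsilon^{1+\alpha}\psi(\cdot/\varepsilon)$ and $f$ belong to $\mathfrak F_j$ for all small $\varepsilon$. Denote corresponding solutions by $\eta$ and $\eta'$. Set

$$
w^\pm=z^\pm-z'^\pm,\qquad w_0=w^\pm(0)=\kappa\varepsilon^{1+\alpha}\psi(k\cdot x/\varepsilon)\,k^\perp .
$$

We consider times $t\le\varepsilon/(k\cdot b(0))$. All $O(\cdot)$ bounds below are uniform in $x$ and $\varepsilon$.

### 7.2. An Energy Bound for the Reflected Wave

Since $A(0)=A'(0)=-\nabla p_0$, Hölder continuity in time gives $A-A'=O(\varepsilon^\alpha)$ and $\nabla w^\pm=O(\varepsilon^\alpha)$. Also $\partial_tw^\pm=A-A'\pm Xw^\pm$. Hence

$$
w^\pm=O(\varepsilon^{1+\alpha}),\qquad F-F'=O(\varepsilon^{1+\alpha}),\qquad\eta-\eta'=O(\varepsilon^{2+\alpha}).
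$$

With $\bar q=q'-q$, the momentum equations give $A-A'=\nabla\bar q+O(\varepsilon^{1+\alpha})$. In particular, $\nabla\bar q=O(\varepsilon^\alpha)$. On $\operatorname{supp}\chi^\pm$ it follows that

$$
y^\pm:=w^\pm-w_0\circ\phi_{\pm t}=I^\pm(A-A')=\nabla P^\pm+O(\varepsilon^{2+\alpha}),\qquad P^\pm:=I^\pm\bar q .
\tag{7.1}
$$

The functions $P^\pm$ vanish on $\Gamma$. Where both are defined, $P^+-P^-=O(\varepsilon^{2+\alpha})$. Let $P=\sum\chi^\pm P^\pm$. We claim that

$$
\|\nabla P\|_{L^2(\Omega)}\le C\varepsilon^{2+\alpha}.
\tag{7.2}
$$

Write $\mathcal O$ for any quantity bounded by $C\varepsilon^{2+\alpha}\|\nabla P\|_{L^2}$. By (7.1) and Poincaré's inequality,

$$
\int_\Omega|\nabla P|^2=\sum\int_\Omega y^\pm\cdot\nabla(\chi^\pm P)-\int_\Omega P\,\nabla(P^+-P^-)\cdot\nabla\chi^++\mathcal O .
$$

The last integral is $\mathcal O$ after an integration by parts. It has no boundary terms, since $P|_\Gamma=0$ and $\nabla\chi^+=0$ near $W$.

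Because $\langle z^\pm,\eta\rangle=\langle z'^\pm,\eta'\rangle=0$, the field

$$
\operatorname{adj}(F)\,w^\pm+\operatorname{adj}(\nabla z'^\pm)(\eta-\eta')=w^\pm+O(\varepsilon^{2+\alpha})
$$

is divergence free. Its normal component on $W$ is zero, by (2.3). So $\int w^\pm\cdot\nabla(\chi^\pm P)=\mathcal O$.

Similarly, the Piola transform

$$
\operatorname{adj}(\nabla\phi_{\pm t})\,w_0\circ\phi_{\pm t}=w_0\circ\phi_{\pm t}+O(\varepsilon^{2+\alpha})
$$

is divergence free. On $W$ it vanishes outside $[0,C\varepsilon]\times\{0\}$. Its boundary term is thus at most

$$
C\varepsilon^{1+\alpha}\int_0^{C\varepsilon}|P(x_1,0)|\,dx_1=\mathcal O,
$$

by the trace and Poincaré inequalities at scale $\varepsilon$. This proves (7.2).

### 7.3. Blow-Up at the Contact Point

Take $t=\beta\varepsilon/(k\cdot b(0))$, where $\beta\in(0,1]$ is chosen below, and set

$$
Y_\varepsilon(x)=\varepsilon^{-1-\alpha}\,y^+(t,\varepsilon x).
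$$

These functions are locally bounded in $C^{1+\alpha}$. Since $\langle z^+,\eta\rangle=\langle z'^+,\eta'\rangle=0$ and $\operatorname{div}w_0=0$, we have $\operatorname{div}y^+=O(\varepsilon)$. On $W^+$ we have $w^+\cdot n=0$.

By (7.1) and (7.2), a subsequence of $Y_\varepsilon$ converges to $\nabla\Pi$, where $\Pi$ is $C^{2+\alpha}$ on bounded subsets of $\overline K$ and

$$
\Delta\Pi=0,\qquad\nabla\Pi\in L^2(K),\qquad\Pi|_{\vartheta=\theta}=0,\qquad
\partial_2\Pi(x_1,0)=h(x_1):=\kappa|k_1|\,\psi(\beta-|k_1|x_1).
\tag{7.3}
$$

We show that (7.3) is impossible for a suitable $\beta$.

*Case $\lambda\in\{1,2\}$.* Take $\beta=3/4$, so that $h(0)\ne0$ and $h'(0)\ne0$. If $\theta=\pi/2$, the Dirichlet condition gives $\partial_2\Pi(0)=0$, contradicting $h(0)\neq0$. If $\theta=\pi/4$, it gives

$$
0=(\partial_1+\partial_2)^2\Pi(0)=2\,\partial_1\partial_2\Pi(0)=2h'(0),
$$

again a contradiction.

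*Case $\lambda\notin\{1,2\}$.* Take $\beta=1$. Then $h\ge0$ has compact support, and $h(x_1)=c\,x_1^{1+\alpha}$ near $0$, with $c>0$. Apply Green's formula to $\Pi$ and $|x|^{-\lambda}\cos\lambda\vartheta$ on $K\cap\{\epsilon<|x|<\varrho\}$.

As $\nabla\Pi\in L^2$, there is a sequence $\varrho\to\infty$ along which $\varrho\int_{|x|=\varrho}|\nabla\Pi|^2\to0$. Since $\Pi$ vanishes on one side of $K$, the contribution of the outer arc tends to zero along this sequence. On the inner arc we insert the Taylor expansion of $\Pi$ at $0$, where $\Pi(0)=0$. This gives constants $a_1,a_2$ such that

$$
\int_\epsilon^\infty h(s)\,s^{-\lambda}\,ds=a_1\epsilon^{1-\lambda}+a_2\epsilon^{2-\lambda}+O(\epsilon^{2+\alpha-\lambda})\qquad(\epsilon\to0).
$$

If $\lambda<2+\alpha$, the left side has a finite positive limit, while the right side either diverges or tends to zero. If $\lambda=2+\alpha$, the left side diverges logarithmically, while the right side is bounded or diverges like a power. Both are impossible.

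Thus every $\mathfrak F_j$ is nowhere dense, and Theorem 1.2 follows. ∎

## Appendix A. Equilibria with Prescribed Contact Angles

For $\theta=\pi/2$, take a rectangle with a uniform field normal to two of its sides, and $p=0$.

Let $0<\theta<\pi/2$, and define $\xi_0>0$ by $\sinh\xi_0=\pi/2-\theta$. On the rectangle $\{\zeta=\xi+i\upsilon:|\xi|\le\xi_0,\ 0\le\upsilon\le\pi\}$ set

$$
Z(\zeta)=\int_0^\zeta e^{-i\sinh\zeta'}\,d\zeta' .
$$

Then

$$
|Z'|=e^{\cosh\xi\,\sin\upsilon},\qquad\arg Z'=-\sinh\xi\,\cos\upsilon .
$$

So $\operatorname{Re}Z'>0$, and $Z$ is injective on this convex set. The function $\operatorname{Re}Z$ is odd and strictly increasing in $\xi$. Moreover,

$$
\operatorname{Re}Z(\xi_0+i\upsilon)\ge L:=\operatorname{Re}Z(\xi_0),
$$

with equality at $\upsilon=0,\pi$. Hence

$$
\Omega=Z\big(\{|\operatorname{Re}Z|<L,\ 0<\upsilon<\pi\}\big)
$$

is bounded by two segments on the lines $x_1=\pm L$ and by the images of $\upsilon=0$ and $\upsilon=\pi$. The formula for $\arg Z'$ shows that all four angles equal $\theta$.

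Let $b=\nabla(\xi\circ Z^{-1})$, which in complex notation is $Z'/|Z'|^2$. This field is smooth, divergence free and curl free, with $b_1>0$. It is tangent to the two arcs and has modulus $1$ on them. Therefore

$$
v=0,\qquad B=b,\qquad p=\tfrac12(|b|^2-1)
$$

is a stationary solution of (1.1). It satisfies $-\partial_np<0$ on the whole free boundary. The shear flows of §7.1 provide an infinite-dimensional space of non-stationary compatible data through each of these equilibria.
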